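\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SSp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\van}{\operatorname{van}}
\newcommand{\mic}{\mathrm{mic}}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\w}{\mathbf w}
\newcommand{\mf}{\mathfrak}

\begin{document}

\title[On the adjoint $L$-function and wavefront sets]{On the adjoint $L$-function and wavefront sets of the $p$-adic $\SSp(2n)$ and $\SO(2n+1)$}
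\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The order of the pole at $s=1$ of an adjoint $L$-function is the dimension of a space of nilpotent elements of the dual Lie algebra. For every $L$-parameter of $\SSp(2n)$ or split $\SO(2n+1)$ over any $p$-adic field, we show that this space determines the wavefront set of the microlocal packet. The criterion of Gross-Prasad and Rallis is the case of the regular nilpotent orbit. We also disprove the two analogues conjectured by Liu, Lo and Shahidi, for $L$-packets and for their Aubert duals.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, with absolute value $\nu$, and let $G$ be $\SSp(2n)$ or the split $\SO(2n+1)$ over $F$. Arthur \cite{Ar} partitions the irreducible representations of $G(F)$ into $L$-packets $\Pi_\varphi$, indexed by Weil-Deligne parameters $\varphi=(\rho,N)$ with values in the dual group $\widehat G$. The order of the pole of $L(s,\varphi,\Ad)$ at $s=1$ is the dimension of
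$$
 \PP_\varphi=\{Y\in\widehat{\mf g}:\ [N,Y]=0,\ \ \Ad(\rho(w))Y=\nu(w)^{-1}Y\text{ for }w\in W_F\}.
$$
Gross-Prasad \cite[Conj.\ 2.6]{GP} and Rallis conjectured that $\Pi_\varphi$ has a generic member exactly when $\PP_\varphi=0$. Asgari and Schmidt \cite{AS} proved this for the non-supercuspidal representations of $\GSp(4,F)$. Gan and Takeda \cite{GT} completed that case, and Gan and Ichino \cite[App.\ B]{GI} gave a proof covering the classical groups.

In this article we ask what the $L$-function says when it does have a pole. The elements of $\PP_\varphi$ are nilpotent, so each has a Barbasch-Vogan dual $d(Y)$, a nilpotent orbit of $G$. Say that a representation \emph{reaches} a geometric nilpotent orbit $\OO$ if $\OO$ lies in the Zariski closure of an orbit in its local character expansion. To reach the regular orbit is to be generic. Let $\Pi^\mic_\varphi$ be the microlocal packet of $\varphi$, defined in Section \ref{weil}. Our main result, Theorem \ref{main} below, holds for all $p$.

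\emph{Let $\varphi$ be any $L$-parameter of $G$ and $\OO$ any geometric nilpotent orbit. Some member of $\Pi_\varphi^\mic$ reaches $\OO$ if and only if $\OO\leq d(Y)$ for all $Y\in\PP_\varphi$.}

We have $\Pi_\varphi\subset\Pi_\varphi^\mic$, with equality if $\PP_\varphi=0$. The case of the regular orbit is therefore the criterion of Gross-Prasad and Rallis, and for $n=2$ it gives the theorem of \cite{AS}. In the language of ABV-packets (Remark \ref{ABV}), the statement is the generalized Shahidi conjecture of Hazeltine, Liu, Lo and Shahidi \cite[Conj.\ 1.6]{HLLS}. Its regular case was treated in \cite{CDFZ}. The map $d$ sees only special orbits, but we also recover the dense Jordan type in $\PP_\varphi$ itself from the stable character of the packet (Proposition \ref{Lambda}).

The passage to microlocal packets is necessary. Liu, Lo and Shahidi proposed two other generalizations, one for $L$-packets and one for their Aubert duals \cite[Conj.\ 1.11, 1.12]{HLLS}. Theorem \ref{counter} shows that both are false over every $F$.

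The closest earlier work concerns Arthur packets, where the analogous statement is Jiang's conjecture; see \cite{LS}. For split classical groups and large $p$, Atobe and Ciubotaru \cite[Thm.\ 1.4]{AC} show that the predicted orbit occurs in an Arthur packet and that all other orbits occurring have smaller dimension. Under a further hypothesis they obtain the upper bound conjectured in \cite{CK} and \cite[Conj.\ 1.1]{HLLS}; an unconditional proof of that bound is announced in \cite{HLLS}. We need the bound for all $p$ as an ingredient, and include a proof (Proposition \ref{upper}).

The main issue here is existence for an \emph{arbitrary} parameter. Parabolic induction produces representations reaching the predicted orbit, but the constituent responsible can have the wrong parameter. We separate the parameters by a character germ at an involution. Comparing germs through twisted endoscopy is the method of Konno \cite{Ko} and Varma \cite{V2}, also used in \cite{AC,LS}. Throughout we rely on Arthur's classification, with the complements in \cite{AGIKMS}. Even orthogonal, unitary and exceptional groups are not treated.

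\section{Notation and Definitions}

\subsection{Group-theoretic definitions}
Write $G=G_n$. Put $\epsilon=1$ if $G$ is symplectic, $\epsilon=0$ otherwise, and $m=2n+\epsilon$. Then $\widehat G$ is $\SO(V)$ or $\SSp(V)$, with $V=\C^m$. We identify geometric nilpotent orbits with Jordan types. For a partition $\lambda$ put
$$
 c_j(\lambda)=\sum_i\min(\lambda_i,j)\qquad(j\geq0).
$$
This is $\dim\ker X^j$ for $X$ of type $\lambda$. It is concave in $j$ and additive for unions, and $c_j(\lambda^t)=\lambda_1+\dots+\lambda_j$. We have $\lambda\leq\mu$ if and only if $c_j(\lambda)\geq c_j(\mu)$ for all $j$. If $X$ preserves a filtration and has types $\lambda^{(i)}$ on the graded pieces, then $\lambda$ is at most the row-wise sum of the $\lambda^{(i)}$. Hence
\begin{equation}\label{filt}
 c_{j_1+j_2+\cdots}(\lambda)\geq\sum_ic_{j_i}(\lambda^{(i)}).
\end{equation}

Let $\beta$ be a partition of $m$. Write $\beta=\beta^+\cup\beta^-$, where $\beta^+$ consists of the parts congruent to $m$ modulo $2$. List the parts of $\beta^+$ in decreasing order. If $\epsilon=1$, append $-1$. If $\epsilon=0$, put $\infty$ in front, and append $0$ if this is needed to make the length even. Divide the list into consecutive pairs $(b,b')$, and replace each pair having $b>b'$ by $(b-1,b'+1)$. Discard $\infty$ and zeros, and take the union with $\beta^-$. The result $\beta^\natural=(\beta^+)^\natural\cup\beta^-$ is a Jordan type for $G$, and
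\begin{equation}\label{natural}
 c_j(\beta^\natural)=c_j(\beta)-\epsilon+
 \begin{cases}1&\text{if $b'<j<b$ for one of the pairs},\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{comb}
{\rm(a)} A Jordan type $\lambda$ for $G$ satisfies $\lambda\leq\beta^\natural$ if and only if $c_j(\lambda)\geq c_j(\beta)-\epsilon$ for all $j$.

{\rm(b)} If $\beta=\beta^+$, the orbits $\beta$ of $\widehat G$ and $\beta^\natural$ of $G$ have the same dimension.
\end{lemma}

\begin{proof}
(a) By (\ref{natural}) we must show that the inequalities, if they all hold, are strict for $b'<j<b$. Suppose first that $j\not\equiv m$ modulo $2$. For $X\in\mf g$ the form $(X^ju,v)$ is alternating, so $X^j$ has even rank and $c_j(\lambda)\equiv m+1$. Counting the odd terms in $\sum\min(\beta_i,j)$ shows that $c_j(\beta)$ is even, so $c_j(\beta)-\epsilon\equiv m$. The inequality is therefore strict. If $j\equiv m$, then $j\pm1$ lie in the same open interval and $j$ is not a part of $\beta$. Thus $c_\bullet(\beta)$ is linear on $[j-1,j+1]$, and concavity of $c_\bullet(\lambda)$ applies.

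(b) The two groups have the same dimension. Twice the dimension of a centralizer is $\sum(2i-1)\lambda_i\pm\#\{\text{odd parts}\}$, with the plus sign in the symplectic case. First alter the pair containing $\infty$ or $-1$, and change the group. The two terms change by $1,-1$ if $\epsilon=0$, and by $1-2l,\,2l-1$ if $\epsilon=1$ and $\beta$ has $l$ parts. Each further alteration changes them by $2,-2$.
\end{proof}

For a Jordan type $\alpha$ of $\widehat G$, the dual $d(\alpha)$ of \cite[App.\ A]{BV} is obtained from $\alpha^t$ by raising the largest part by one ($\epsilon=0$) or lowering the smallest part by one ($\epsilon=1$), and then collapsing. By (\ref{natural}) and Lemma \ref{comb}(a),
$$
 d(\alpha)=(\alpha^t)^\natural.
$$
The map $d$ reverses the order, and $d(\alpha)$ is regular only for the zero orbit.

\subsection{$p$-adic definitions}
We use the symbols $\times$ and $\rtimes$ for normalized induction. Supercuspidal representations $\tau$ of general linear groups are identified with irreducible representations of $W_F$. The \emph{exponent} of $\tau$ is the real $x$ for which $\nu^{-x}\tau$ is unitary. Let $\tau[a]$ be the indecomposable Weil-Deligne representation with constituents $\nu^{-(a-1)/2}\tau,\dots,\nu^{(a-1)/2}\tau$, and also the corresponding essentially square-integrable representation. Its \emph{top} is $\nu^{(a-1)/2}\tau=\ker N$.

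For a virtual representation $\pi$ of $G_n(F)$, let $\Jac_\tau\pi$ be the coefficient of $\tau$ in its normalized Jacquet module along $\GL(\dim\tau)\times G_{n-\dim\tau}$. For a \emph{word} $\w=(\tau_1,\dots,\tau_l)$ put $\Jac_\w=\Jac_{\tau_l}\cdots\Jac_{\tau_1}$ and $\w^\vee=(\tau_1^\vee,\dots,\tau_l^\vee)$. If $\pi$ is irreducible and $\Jac_\w\pi\neq0$, then $\pi$ embeds in $\tau_1\times\dots\times\tau_l\rtimes\pi'$ for a constituent $\pi'$ of $\Jac_\w\pi$. An irreducible representation of a general linear group is generic if and only if its supercuspidal Jacquet modules contain a word with non-increasing exponents \cite[6.1, 8.1]{Ze}.

The Aubert involution $D$ \cite{Au} sends an irreducible $\pi$ to $\pm\hat\pi$, with $\hat\pi$ irreducible. It commutes with induction, and $\Jac_\w D=D\Jac_{\w^\vee}$.

Fix an additive character $\psi\neq1$ and a uniformizer $\varpi$ of $F$. Let $\pi$ be a finite length representation of $G(F)$, or of $\GL(m,F)\rtimes\langle\theta\rangle$, where $\theta$ is the pinned outer involution. Near a semisimple element $s$ its character has an expansion \cite{HC,Cl}
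$$
 \Theta_\pi(s\exp X)=\sum_\OO a_{s,\OO}(\pi)\,\hat\mu_\OO(X)\qquad(X\in\mf g_s),
$$
over the rational nilpotent orbits of the centralizer. Fourier transforms use $\psi(\tr XY)$, and $\mu_\OO$ is the self-dual symplectic measure. The germs $\hat\mu_\OO$ are linearly independent, and $\hat\mu_\OO(t^2X)=|t|^{-\dim\OO}\hat\mu_\OO(X)$. We say that $\OO$ \emph{occurs} in $\pi$ if $a_{1,\OO}(\pi)\neq0$. So $\pi$ reaches $\lambda$ if an orbit of type $\geq\lambda$ occurs in it.

For a nilpotent $X$ and a cocharacter $S$ giving $X$ weight $-2$, let $\Wh_{X,S}$ be the exact functor of degenerate Whittaker coinvariants of \cite{MW}. We omit $S$ when it is a neutral element $h$ for $X$. We use the following facts from \cite[I.16, I.17, II.1.3, II.2]{MW}; see \cite{V1} for $p=2$.
\begin{enumerate}
\item[(W1)] If $\Wh_{X,S}(\pi)\neq0$, then $X$ is in the closure of an orbit occurring in $\pi$. If $X$ lies in an orbit $\OO$ maximal among those occurring, then $\dim\Wh_{X,S}(\pi)=a_{1,\OO}(\pi)$ for every $S$.
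\item[(W2)] Let $Z$ be a cocharacter defining a parabolic subalgebra $\mf m\oplus\mf n$, and let $X,h\in\mf m$. For large $t$, the space $\Wh_{X,h+tZ}(\pi)$ is $\Wh_X$ of the Jacquet module of $\pi$.
\item[(W3)] An orbit occurring in a constituent of the representation induced from $\sigma$ meets $\overline{\OO}+\mf n$ for some $\OO$ occurring in $\sigma$.
\item[(W4)] A product $\prod_i\widehat{\tau_i[a_i]}$ has a unique maximal orbit. Its coefficient is $1$, and its type is the transpose of the Jordan type of $N$ on $\bigoplus\tau_i[a_i]$.
\end{enumerate}

\subsection{Weil group representations}\label{weil}
Write $\varphi_\pi$ for the parameter of $\pi$, and $\alpha(\varphi)$ for the Jordan type of $N$. Let $S_\varphi$ be the sum, in the Grothendieck group, of the standard modules of the members of $\Pi_\varphi$. We use three consequences of Arthur's classification.
\begin{enumerate}
\item[(A1)] Write $\varphi=\varphi_0\oplus\bigoplus_{i=1}^r(\delta_i\oplus\delta_i^\vee)$ with $\varphi_0$ discrete and $\delta_i$ indecomposable. Then $S_\varphi=\delta_1\times\dots\times\delta_r\rtimes S_{\varphi_0}$ \cite[\S2.4]{Ar}.
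\item[(A2)] Let $\varphi$ be discrete. Then $\Jac_\tau$ vanishes on $\Pi_\varphi$ unless $\tau$ is the top of a summand $\tau_0[a]$ with $a\geq2$. In that case $\Jac_\tau S_\varphi=S_{\varphi^-}$, where $\varphi^-$ has $\tau_0[a-2]$ in place of $\tau_0[a]$. If $a>2$ and $\varphi^-$ is discrete, $\Jac_\tau$ is a bijection $\Pi_\varphi\to\Pi_{\varphi^-}$ \cite[Lemmas 7.2, 7.3]{X1}.
\item[(A3)] $DS_\varphi$ is a linear combination of the $S_{\varphi'}$. Let $I_\varphi$ be the product of the $\hat\delta$ over all indecomposable summands $\delta$ of $\varphi$, arranged symmetrically around those of $\varphi_0$. It extends to $\GL(m,F)\rtimes\langle\theta\rangle$, and its twisted character is the transfer of $\pm DS_\varphi$.
\end{enumerate}
For discrete $\varphi$, (A3) is \cite[\S2.2]{Ar} combined with the compatibility of $D$ with twisted transfer \cite[App.\ A]{X2}. The general case follows by parabolic induction. For our two groups the transfer factor is trivial \cite{Wa}. The identity thus says that the two characters, each multiplied by the square root of its Weyl discriminant, agree up to a non-zero constant at strongly regular $\tilde g\in\GL(m,F)\theta$ and $g\in G(F)$ whenever $\tilde g^2$ and $g$ have the same eigenvalues other than $1$.

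Fix $\rho$, with centralizer $H\subset\widehat G$, and let $\mf v^\pm\subset\widehat{\mf g}$ be the eigenspaces of $\Ad\circ\rho$ for $\nu^{\pm1}$. They are dual to each other. The set $\Phi(\rho)$ of parameters with first component $\rho$ corresponds to the finite set of orbits $C_\varphi=H\cdot N$ in $\mf v^+$, and is ordered by closure. The ranks of the powers of $N$ on the isotypic components of $V$ determine $\varphi$. Hence
\begin{equation}\label{strict}
 \varphi'>\varphi\quad\Longrightarrow\quad\alpha(\varphi')>\alpha(\varphi).
\end{equation}

The space $\PP_\varphi\subset\mf v^-$ is the conormal space to $C_\varphi$ at $N$. Take a generic $Y\in\PP_\varphi$, and call its Jordan type $\alpha^*(\varphi)$ the \emph{polar orbit}. Negating all exponents in $\rho$ does not change the $W_F$-submodules of $V$, and turns $Y$ into a monodromy operator. The complex conjugate of the resulting parameter is an element $\varphi^*\in\Phi(\rho)$ with $\alpha(\varphi^*)=\alpha^*(\varphi)$. These two operations replace each constituent $\tau$ by $\tau^\vee$. By Pyasetskii's theorem \cite{Py}, $\varphi\mapsto\varphi^*$ is a permutation of $\Phi(\rho)$.

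Near $N$, the space $\mf v^+$ is the product of a neighborhood in $C_\varphi$ and an affine transversal slice, compatibly with the orbits. Let $y$ be the function $N'\mapsto\tr((N'-N)Y)$ on the slice, extended to be constant along the first factor. Its differential at $N$ is $Y$. For a constructible function $f$ let $\van_y(f)$ be the Euler characteristic of the vanishing cycles: $f(N)$ minus the Euler integral of $f$ over the Milnor fibre of $y$ at $N$. Put
\begin{equation}\label{eta}
 \eta_\varphi=\sum_{\varphi'\in\Phi(\rho)}\van_y(1_{C_{\varphi'}})\,S_{\varphi'}
 \ \in\ S_\varphi+\sum_{\varphi'>\varphi}\mathbb Z\,S_{\varphi'}.
\end{equation}
The \emph{microlocal packet} $\Pi^\mic_\varphi$ consists of the irreducible representations with non-zero coefficient in $\eta_\varphi$.

\begin{rem}\label{ABV}
Up to sign, the coefficient of $\pi$ is the multiplicity of the conormal bundle of $C_\varphi$ in the characteristic cycle of the function $\varphi'\mapsto[S_{\varphi'}:\pi]$. The Kazhdan-Lusztig hypothesis, for which see \cite{So}, identifies this function up to sign with the stalk Euler characteristic of the perverse sheaf of $\pi$. It therefore identifies $\Pi_\varphi^\mic$ with the part on $G(F)$ of the ABV-packet of \cite{CFMMX}. Our proofs do not use this identification.
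\end{rem}

\section{Computations of Jacquet modules and germs}

\subsection{Jacquet modules of stable characters}
A \emph{flag of type} $\w=(\tau_1,\dots,\tau_l)$ is a chain $U$ of totally isotropic $W_F$-submodules $0=U_0\subset\dots\subset U_l$ of $V$ with $U_i/U_{i-1}\cong\tau_i$. By Witt's theorem, $H$ is transitive on flags of a given type. An $N$-stable flag defines a parameter $\varphi_U$ on $U_l^\perp/U_l$. We write $\chi$ for the Euler characteristic.

\begin{lemma}\label{flags}
We have
$$
 \Jac_\w S_\varphi=\sum_{\varphi'}\chi\{U\text{ of type }\w:\ U\text{ is $N$-stable},\ \varphi_U=\varphi'\}\;S_{\varphi'}.
$$
\end{lemma}

\begin{proof}
By Fubini's theorem for $\chi$ we may assume $\w=(\tau)$. Then $U_1\subset\ker N$. Decompose $\varphi$ as in (A1). The torus $(\C^\times)^r$ scaling the $\delta_i$ acts on each of the varieties in question, so it suffices to count its fixed points. These are the tops isomorphic to $\tau$ of the $\delta_i$, of the $\delta_i^\vee$, and of the summands $\tau_0[a]$ of $\varphi_0$ with $a\geq2$. Indeed, $\ker N$ is multiplicity free on $\varphi_0$, and a summand with $a=1$ is not isotropic. By Tadi\'c's formula \cite{Ta} and (A2), $\Jac_\tau(\delta_1\times\dots\times\delta_r\rtimes S_{\varphi_0})$ has exactly one term for each such top, namely $S_{\varphi_U}$.
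\end{proof}

\begin{lemma}\label{word}
For each $\varphi\in\Phi(\rho)$ there is a word $\w(\varphi)$ such that $\Jac_{\w(\varphi)}\pi\neq0$ for all $\pi\in\Pi_\varphi$, and such that every element of $\mf v^+$ stabilizing a flag of type $\w(\varphi)$ lies in $\overline{C_\varphi}$.
\end{lemma}

\begin{proof}
Let $V_c$ be the sum of the summands $\tau[a]$ of $\varphi$ with $\tau$ of exponent $c$. Order the irreducible constituents of $\bigoplus_{c<0}V_c$ by increasing $c$, and for fixed $c$ by decreasing exponent. This gives a flag $U$; let $\w(\varphi)$ be its type. The first assertion follows from the Langlands embedding of $\pi$, because the product of the $\tau[a]$ with given $c$ is irreducible and its Jacquet module contains all shuffles of their words.

Let $\mf p=\bigoplus_{c\leq0}\widehat{\mf g}_c$ for the induced grading. The stabilizer of $U$ in $\mf v^+$ lies in $\mf v^+\cap\mf p$. For the $\mf{sl}(2)$-triple of $N$, the spaces $\mf h\cap\widehat{\mf g}_c$ and $\mf v^+\cap\widehat{\mf g}_c$ are the weight spaces of weights $-2c$ and $2-2c$ in one $\mf{sl}(2)$-module. So $\ad(N)$ maps $\mf h\cap\mf p$ onto $\mf v^+\cap\mf p$, and $\mf v^+\cap\mf p\subset\overline{C_\varphi}$. Transitivity of $H$ completes the proof.
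\end{proof}

Part (c) below is a weak form of the expected identity $D\eta_\varphi=\pm\eta_{\varphi^*}$ \cite[Conj.\ 13.1]{C7}. It is suggested by the relation between $D$ and the Fourier transform found by Evens and Mirkovi\'c \cite{EM}.

\begin{proposition}\label{triang}
Let $\varphi\in\Phi(\rho)$.

{\rm(a)} If $\pi$ is a constituent of $S_\varphi$, then $\varphi_\pi\in\Phi(\rho)$ and $\varphi_\pi\geq\varphi$.

{\rm(b)} $\Pi_\varphi\subset\Pi^\mic_\varphi$, with equality if $\PP_\varphi=0$.

{\rm(c)} $D\eta_\varphi=\sum_{\varphi'\geq\varphi^*}b_{\varphi'}S_{\varphi'}$ with $b_{\varphi^*}\neq0$. In particular $\varphi_{\hat\pi}\geq\varphi^*$ for every $\pi\in\Pi_\varphi^\mic$.
\end{proposition}

\begin{proof}
(a) Choose $\w$ such that $\Jac_\w\pi$ contains a supercuspidal $\sigma$. By Lemma \ref{flags}, $\sigma$ occurs in some $S_{\varphi_U}$, and (A1) forces $\varphi_U=\varphi_\sigma$. Thus $\rho$ is determined by the supercuspidal support of $\pi$. As $\pi$ also occurs in $S_{\varphi_\pi}$, we get $\varphi_\pi\in\Phi(\rho)$. Now $\Jac_{\w(\varphi_\pi)}S_\varphi\neq0$, so $\varphi\leq\varphi_\pi$ by Lemmas \ref{flags} and \ref{word}.

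(b) The inclusion follows from (a) and (\ref{eta}). If $\PP_\varphi=0$, then $C_\varphi$ is open and $\eta_\varphi=S_\varphi$.

(c) We first show that $\Jac_\w\eta_\varphi=0$ if $Y$ stabilizes no flag of type $\w$. Consider the vector bundle of pairs $(U,N')$, with $U$ of type $\w$ and $N'\in\mf v^+$ stabilizing $U$. Its projection $\mathrm{pr}$ to $\mf v^+$ is proper. By Lemma \ref{flags}, the coefficients of $\Jac_\w\eta_\varphi$ are of the form $\van_y(\mathrm{pr}_*f)$, where $f(U,N')$ depends only on the parameter induced on $U_l^\perp/U_l$. So $f$ is invariant under translation in the fibres by $\mf v^+\cap\mf n_U$, where $\mf n_U$ is the nilradical of the stabilizer of $U$.

Since $Y\notin\mf n_U^\perp$, the form $Y$ is non-zero on $\mf v^+\cap\mf n_U$. Near any $(U,N)$ we may therefore choose coordinates in which $y\circ\mathrm{pr}$ is the first coordinate and $f$ is independent of it. The vanishing cycles of $f$ at $(U,N)$ are then zero. Vanishing cycles commute with proper direct image \cite[Prop.\ 4.2.11]{Di}, which proves our claim.

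By (A3) we may write $D\eta_\varphi=\sum b_{\varphi'}S_{\varphi'}$. Only $\varphi'\in\Phi(\rho)$ appear, by (a) and its proof, since $D$ preserves supercuspidal support. Let $\varphi'$ be minimal with $b_{\varphi'}\neq0$, and put $\w=\w(\varphi')$. Lemmas \ref{flags} and \ref{word} give
$$
 D\Jac_{\w^\vee}\eta_\varphi=\Jac_\w D\eta_\varphi=b_{\varphi'}\Jac_\w S_{\varphi'}\neq0.
$$
So $Y$ stabilizes a flag of type $\w^\vee$. Equivalently, the monodromy operator of $\varphi^*$ stabilizes one of type $\w$, and $\varphi^*\leq\varphi'$.

The $D\eta_\varphi$ and the $S_{\varphi^*}$, for $\varphi\in\Phi(\rho)$, are two bases of the same space. We have shown that the transition matrix is triangular, so its diagonal entries are non-zero. The last assertion follows from (a).
\end{proof}

\subsection{Exponents attached to maximal orbits}
The idea that a maximal orbit determines an exponent is due to M{\oe}glin \cite{Mo}. We compute it with the deformation of Gomez, Gourevitch and Sahi \cite{GGS}. Put $\kappa(k)=0$ for even $k$ and $\kappa(k)=2\epsilon-1$ for odd $k$.

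\begin{lemma}\label{exponent}
Let $\pi$ be irreducible, with a maximal orbit of type $\mu$ in which the part $k$ occurs at least five times. Then the Jacquet module of $\pi$ along $M=\GL(k)\times G_{n-k}$ has a constituent $\gamma\otimes\pi'$ with $\gamma$ generic and
$$
 |\omega_\gamma|=\nu^{-(c_k(\mu)-k+\kappa(k))/2},
$$
where $\omega_\gamma$ is the central character.
\end{lemma}

\begin{proof}
The multiplicity space of the part $k$ is symplectic or quadratic of dimension at least $5$, hence isotropic. So we may take $X$ in the orbit and $h$ in $\mf m$, with $X$ regular in $\mf{gl}(k)$. The center $A$ of $\GL(k,F)$ lies in the special isometry group $\Gamma$ of the multiplicity space. Let $Z$ be the corresponding cocharacter, with weights $1,0,-1$ on the standard representation, and $\mf n$ the sum of its positive weight spaces in $\mf g$.

For real $t\geq0$ let $\mf u_t$, $\mf u_t^>$, $\mf w_t$ be the sums of the eigenspaces of $h+tZ$ with eigenvalues $\geq1$, $>1$, $=1$. The form $\tr(X[\cdot,\cdot])$ on $\mf u_t$ has radical $\mf u_t^>\oplus\mf w_t^X$, where the superscript denotes the centralizer of $X$. By a polarization at $t$ we mean an $A$-stable maximal isotropic subspace $\mf l\subset\mf u_t$. It is a subalgebra, and $\psi_X(\exp B)=\psi(\tr XB)$ is a character of $\exp\mf l$.

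By the Stone-von Neumann theorem, the $\psi_X$-coinvariants of $\pi$ under the radical have the form $\Omega_t\otimes W_t$, with $\Omega_t$ the Heisenberg representation. For integral $t$ we have $W_t=\Wh_{X,h+tZ}(\pi)$. Let $A$ act unitarily on $\Omega_t$. The Schr\"odinger model shows that it acts on the line of $(\exp\mf l,\psi_X)$-coinvariants with absolute value $|\det_{\mf u_t/\mf l}|^{-1/2}$. Hence, up to a unitary twist, the $A$-module
$$
 J_t=\pi_{\exp\mf l,\psi_X}\otimes|{\det}_{\mf l}|^{-1/2}\cong W_t\otimes|{\det}_{\mf u_t}|^{-1/2}
$$
does not depend on $\mf l$.

Suppose that no eigenvalue crosses $1$ in the open interval $(t,t')$, and let $u$ lie in this interval. Let $\mf l$ be the sum of $\mf u_u^>$ and a Lagrangian of $\mf w_u=\mf w_0\cap\mf m$. The weights of $h$ on $\mf g^X$ are non-positive, so $\mf w_t^X$ and $\mf w_{t'}^X$ lie in $\mf n$. The form pairs opposite weights of $Z$. It follows that $\mf l$ is a polarization at $t$ and $\mf l\oplus\mf w_{t'}^X$ is one at $t'$. So $J_{t'}$ is a quotient of $J_t\otimes|\det_{\mf w_{t'}^X}|^{-1/2}$. The spaces $\mf w^X_{t'}$ with $t'>0$ add up to $\mf n^X$. For large $t$, then, $J_t$ is a quotient of a unitary twist of $J_0\otimes|\det_{\mf n^X}|^{-1/2}$.

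By (W1), $W_0$ is a finite-dimensional smooth representation of a finite cover of $\Gamma$. Its kernel is open and normal, so it contains the unipotent subgroups and has finite index. Also $|\det_{\mf u_0}|=1$ on $\Gamma$. The eigenvalues of $A$ on $J_0$ thus have absolute value $1$. For large $t$, $J_t$ is $\Wh_X$ of the normalized Jacquet module, and is non-zero by (W1). We obtain a constituent $\gamma\otimes\pi'$ with $\gamma$ generic and $|\omega_\gamma|=|\det_{\mf n^X}|^{-1/2}$.

The part of $\mf n^X$ of weight $1$ has dimension $c_k(\mu)-2k$. The part of weight $2$ is the kernel of $X$ on $\mathrm{Sym}^2F^k$ if $\epsilon=1$ and on $\wedge^2F^k$ if $\epsilon=0$. It has dimension $(k+\kappa(k))/2$. This gives the formula.
\end{proof}

\begin{proposition}\label{upper}
If an irreducible $\pi$ reaches $\lambda$, then $\lambda\leq d(\alpha(\varphi_{\hat\pi}))$.
\end{proposition}

\begin{proof}
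Put $\varphi=\varphi_{\hat\pi}$ and $\alpha=\alpha(\varphi)$. We may assume that $\lambda$ is the type of a maximal orbit. By Lemma \ref{comb} we must prove
\begin{equation}\label{goal}
 c_k(\lambda)\geq\alpha_1+\dots+\alpha_k-\epsilon\qquad(k\geq0).
\end{equation}
By (A1), $\pi$ is a constituent of $\hat\delta_1\times\dots\times\hat\delta_r\rtimes\hat\sigma$ with $\sigma\in\Pi_{\varphi_0}$. Using (W3), (W4) and (\ref{filt}), we reduce to discrete $\varphi$. Since $c_\bullet(\lambda)$ is concave and non-decreasing, we may assume that $k\geq1$ and $\alpha_k>\alpha_{k+1}$.

\smallskip
\underline{Step 1:} We lengthen Jordan blocks, a device borrowed from M{\oe}glin's construction of Arthur packets (see \cite{X2}). Let $\tau_1[a_1],\dots,\tau_b[a_b]$, with $a_1\leq\dots\leq a_b$, be the summands of $\varphi$ with $a_i\geq\alpha_k$. Then $\sum\dim\tau_i=k$. Let $\varphi_r$ be the discrete parameter obtained by replacing each $a_i$ by $a_i+2r$.

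Shortening these summands by $2$, in the order $i=1,\dots,b$, leads from $\varphi_r$ to $\varphi_{r-1}$ through discrete parameters. By (A2) there are $\sigma_r\in\Pi_{\varphi_r}$ with $\sigma_0=\hat\pi$ and $\Jac_{\w_r}\sigma_r=\sigma_{r-1}$, where $\w_r$ has non-decreasing exponents. Put $\pi_r=\hat\sigma_r$. Then $\Jac_{\w_r^\vee}\pi_r=\pi_{r-1}$. So the Jacquet module of $\pi_r$ along $\GL(k)^r\times G$ contains $\gamma_r\otimes\dots\otimes\gamma_1\otimes\pi$ with all $\gamma_i$ generic. By (W1) and (W2), $\pi_r$ has a maximal orbit of some type
\begin{equation}\label{mu}
 \mu\geq(k^{2r})\cup\lambda.
\end{equation}

\smallskip
\underline{Step 2:} We bound $\mu_1$. One may also shorten the first summand all the way to $\tau_1[a_1]$, then the second to $\tau_2[a_2]$, and so on, again through discrete parameters. The first stage embeds $\sigma_r$ in $\gamma\rtimes\sigma'$, where $\gamma$ is irreducible and supported on the segment of the $r$ tops removed. By (A2), only the highest of these can begin a word of $\gamma$. Hence $\gamma$ is a twist of $\tau_1[r]$. Continuing, and applying $D$, we see that $\pi_r$ is a constituent of a representation induced from twists of the $\widehat{\tau_i[r]}$ and a representation of $G(F)$. By (W3) and (W4), $\mu_1\leq2k+2n+1$.

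\smallskip
\underline{Step 3:} Suppose that a Jacquet module of $\pi_r$ contains $\gamma_1\otimes\dots\otimes\gamma_l\otimes\pi'$ with the $\gamma_i$ generic representations of $\GL(j,F)$. Choose a word with non-increasing exponents in each $\gamma_i$, apply $D$, and use Lemma \ref{flags}. We get $N$-stable submodules $0=U^0\subset\dots\subset U^l$ of $\varphi_r$, where $U^i/U^{i-1}$ is the supercuspidal support of $\gamma_i^\vee$ and has an $N$-stable flag with non-decreasing exponents. As $N$ raises exponents, $NU^i\subset U^{i-1}$. Hence
\begin{equation}\label{count}
 lj\leq\dim\ker N^l\leq lk+m.
\end{equation}

If the part $j$ occurs at least $2l+4$ times in $\mu$, its multiplicity space has Witt index at least $l$. Then (W1) and (W2) provide such a constituent. By (\ref{count}) and Step 2, the parts of $\mu$ exceeding $k$ have total size bounded independently of $r$. So
$$
 c_k(\mu)=2rk+O(1).
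$$
By (\ref{mu}), $c_{k-1}(\mu)\leq2r(k-1)+O(1)$. The part $k$ therefore occurs at least $2r-O(1)$ times.

\smallskip
\underline{Step 4:} For large $r$ we may apply Lemma \ref{exponent} to $\pi_r$. By Step 3, the support of the resulting $\gamma^\vee$ is a $k$-dimensional submodule of $\ker N$. A Jordan block of length $a$ contributes the exponent $(a-1)/2$ to $\ker N$. Comparing central characters shows that $c_k(\mu)+\kappa(k)$ is a sum of $k$ parts of $\alpha(\varphi_r)$. As this number is $2rk+O(1)$, they are the $k$ lengthened parts. With (\ref{mu}) we obtain
$$
 \alpha_1+\dots+\alpha_k+2rk-\kappa(k)=c_k(\mu)\leq2rk+c_k(\lambda).
$$
Since $\kappa(k)\leq\epsilon$, this proves (\ref{goal}).
\end{proof}

\subsection{Germs at elements of finite order}
The next lemma is a variant of the twisted M{\oe}glin-Waldspurger theorems of \cite{Ko,V2}. We give a proof valid for all $p$.

\begin{lemma}\label{germ}
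Let $\pi$ be a finite length representation of $G(F)$ or of $\GL(m,F)\rtimes\langle\theta\rangle$. Let $s$ have finite order, and let $\OO\subset\mf g_s$ be a rational nilpotent orbit.

{\rm(a)} If $a_{s,\OO}(\pi)\neq0$, then $\OO$ lies in the closure of an orbit occurring in $\pi$.

{\rm(b)} If $\OO$ lies in a maximal orbit of $\pi$ whose coefficient is $1$, then $a_{s,\OO}(\pi)\neq0$.
\end{lemma}

\begin{proof}
Write $\mf g=\mf g_s\oplus\mf q$ orthogonally, and fix $Y\in\OO$. For $f\in C_c^\infty(\mf g)$ and large $j$ put
$$
 T_j(f)=\int_{\mf g}f(B)\,\psi(-\varpi^{-j}\tr YB)\,\pi(\exp\varpi^jB)\,dB.
$$
Substitute $s\exp(\varpi^jB)=\exp(\varpi^jC)\,s\exp(\varpi^jX)\exp(-\varpi^jC)$ with $X\in\mf g_s$ and $C\in\mf q$. Put $C'=\Ad(s^{-1})C$. Since $Y\perp\mf q$ and $[\mf g_s,\mf q]\subset\mf q$, the Campbell-Hausdorff formula gives, uniformly on compact sets,
\begin{align*}
 B&=X+C'-C+O(\varpi^j),\\
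 \varpi^{-j}\tr YB&=\varpi^{-j}\tr YX-\tfrac12\tr(Y[C',C])+O(\varpi^j).
\end{align*}
So there is a quadratic form $Q$ on $\mf q$ such that, for $f=f_1\otimes f_2$ and large $j$,
\begin{equation}\label{packet}
 \tr\bigl(\pi(s)T_j(f)\bigr)=\Bigl(\int_{\mf q}f_2\cdot\psi\circ Q\Bigr)\sum_{\OO'}a_{s,\OO'}(\pi)\int_{\OO'}\hat f_1(\varpi^jY'-\varpi^{-j}Y)\,d\mu_{\OO'}(Y').
\end{equation}
As $\varpi^{2j}\OO'=\OO'$, the term of $\OO'$ vanishes for large $j$ unless $Y\in\overline{\OO'}$.

Let $L$ be a small $s$-stable lattice compatible with the decomposition of $\mf g$. For large $j$, the function $\psi_j(\exp B)=\psi(\varpi^{-2j}\tr YB)$ is a character of the group $K_j=\exp(\varpi^jL)$. The operator $T_j(1_L)/\mathrm{vol}(L)$ is the projection onto its eigenspace $E_j$ in $\pi$.

(a) We may assume that $\OO$ is maximal with $a_{s,\OO}(\pi)\neq0$. Then (\ref{packet}) is non-zero for $f=1_L$, so $E_j\neq0$ for all large $j$. Now apply (\ref{packet}) with $s=1$.

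(b) Let $\bar L$ be the image of $L$ in the symplectic space $\mf g/\mf g^Y$, let $\bar L^\perp\supset\bar L$ be its dual lattice, and put $\mathcal A=\bar L^\perp/\bar L$. By (\ref{packet}) with $s=1$, $\dim E_j$ is the measure of the part of the orbit of $Y$ lying in $\varpi^{-2j}Y+\varpi^{-j}L^\perp$. For large $j$ this part is parametrized by $\varpi^j\bar L^\perp$. The measure is self-dual, so $\dim E_j=|\mathcal A|^{1/2}$.

Choose representatives $B_a\in\mf g$ for $a\in\mathcal A$. The elements $g_a=\exp(\varpi^jB_a)$ normalize $(K_j,\psi_j)$. Their commutators act on $E_j$ through the perfect pairing $\psi(\tr Y[B_a,B_b])$. The operators $\pi(g_a)|E_j$ are therefore linearly independent, and so span $\mathrm{End}(E_j)$. As $\pi(s)$ acts invertibly on $E_j$, some $a$ has $\tr(\pi(sg_a)|E_j)\neq0$ for infinitely many $j$.

For large $j$, $\pi(g_a)T_j(1_L)$ is a multiple of $T_j(f_a)$, where
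$$
 f_a(B)=1_{B_a+L}(B)\,\psi(\tfrac12\tr Y[B_a,B]).
$$
By (\ref{packet}), $Y\in\overline{\OO'}$ for some $\OO'$ with $a_{s,\OO'}(\pi)\neq0$. By (a) and maximality, $\OO'$ and $\OO$ lie in the same orbit of $\mf g$. Since $[\mf g,Y]\cap\mf g_s=[\mf g_s,Y]$, the set $\OO$ is open in the intersection of that orbit with $\mf g_s$. Hence $\OO'=\OO$.
\end{proof}

We now attach a linear form to each nilpotent orbit $\alpha$ of $\widehat G$, special or not. Put $\beta=\alpha^t$ and $m^\pm=|\beta^\pm|$. Identify $\GL(m,F)\theta$ with the set of non-degenerate bilinear forms. A sum of an alternating form and a split symmetric form gives an element $\tilde s$ with $\tilde s^2=\mathrm{diag}(1_{m^+},-1_{m^-})$. Let $s\in G(F)$ satisfy $s^2=1$ and have split $(-1)$-eigenspace of dimension $m^-$. The centralizers of $\tilde s$ and $s$ have the split Lie algebras $\tilde{\mf a}\oplus\mf b$ and $\mf a\oplus\mf b$, where
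$$
 (\tilde{\mf a},\mf a,\mf b)=\begin{cases}(\mf{sp}(m^+),\ \mf{so}(m^++1),\ \mf{so}(m^-))&\text{if }\epsilon=0,\\
 (\mf{so}(m^+),\ \mf{sp}(m^+-1),\ \mf{sp}(m^-))&\text{if }\epsilon=1.\end{cases}
$$
Fix rational orbits $\OO^+\subset\tilde{\mf a}$ and $\OO^-\subset\mf b$ of types $\beta^+$ and $\beta^-$.

For regular semisimple $X\in\tilde{\mf a}$ there is $X'\in\mf a$ with the same non-zero eigenvalues, since $\mf a$ is split. For small $X$ and small $B\in\mf b$ in general position, the elements $\tilde s\exp(X+B)$ and $s\exp(2X'+2B)$ correspond in the sense of (A3). The absolute values of their Weyl discriminants have constant ratio. Thus, for $\eta=DS_\varphi$, the function
\begin{equation}\label{pull}
 (X,B)\longmapsto\Theta_\eta\bigl(s\exp(2X'+2B)\bigr)
\end{equation}
is a non-zero multiple of the germ of $I_\varphi$ at $\tilde s$. By linearity, for any $\eta$ in the span of the $S_\varphi$, it is a combination of the germs $\hat\mu_\OO$ on $\tilde{\mf a}\oplus\mf b$. Let $\Lambda_\alpha(\eta)$ be the coefficient of $\OO^+\times\OO^-$.

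\begin{proposition}\label{Lambda}
The polar orbit $\alpha^*(\varphi)$ is the smallest nilpotent orbit $\alpha$ of $\widehat G$ for which $\Lambda_\alpha(\eta_\varphi)\neq0$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{germ} and (W4) to $I_{\varphi'}$. We find that $\Lambda_\alpha(DS_{\varphi'})$ vanishes unless $\alpha(\varphi')\leq\alpha$, and is non-zero if $\alpha(\varphi')=\alpha$. By Proposition \ref{triang},
$$
 \eta_\varphi=b_{\varphi^*}DS_{\varphi^*}+\sum_{\varphi'>\varphi^*}b_{\varphi'}DS_{\varphi'},\qquad b_{\varphi^*}\neq0.
$$
So $\Lambda_\alpha(\eta_\varphi)=0$ unless $\alpha\geq\alpha(\varphi^*)$. For $\alpha=\alpha(\varphi^*)$, exactly the first term contributes, by (\ref{strict}).
\end{proof}

\section{Wavefront Criterion}

\begin{theorem}\label{main}
Let $G$ be $\SSp(2n)$ or split $\SO(2n+1)$ over a $p$-adic field, and let $\varphi$ be any $L$-parameter of $G$. A geometric nilpotent orbit $\lambda$ is reached by a member of $\Pi^\mic_\varphi$ if and only if $\lambda\leq d(Y)$ for all $Y\in\PP_\varphi$. In particular, $\Pi_\varphi$ has a generic member if and only if $L(s,\varphi,\Ad)$ is holomorphic at $s=1$.
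\end{theorem}

\begin{proof}
Put $\alpha=\alpha^*(\varphi)$ and $\beta=\alpha^t$. As $d$ reverses the order, the condition on $\lambda$ is $\lambda\leq d(\alpha)$. It is necessary by Propositions \ref{triang}(c) and \ref{upper}.

For the converse we must find a member reaching $d(\alpha)$. By Proposition \ref{Lambda}, $\Lambda_\alpha(\eta_\varphi)\neq0$. Compute (\ref{pull}) for $\eta=\eta_\varphi$ a second time, from the expansions at $s$ of the members of $\Pi_\varphi^\mic$. In both expressions take the coefficient of $\hat\mu_{\OO^-}(B)$, and then the component homogeneous of degree $-\dim\OO^+$ under $X\mapsto t^2X$. In the first expression this component is non-zero. Hence there are $\pi\in\Pi^\mic_\varphi$ and a nilpotent orbit $\OO_1\subset\mf a$ with
$$
 \dim\OO_1=\dim\OO^+,\qquad a_{s,\,\OO_1\times\frac12\OO^-}(\pi)\neq0.
$$
Let $\mu$ be the type of $\OO_1$. By Lemma \ref{germ}(a), $\pi$ reaches $\mu\cup\beta^-$. The necessity already proved and Lemma \ref{comb}(a) give
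$$
 c_j(\mu)+c_j(\beta^-)\geq c_j(\beta^+)+c_j(\beta^-)-\epsilon\qquad(j\geq0).
$$
Lemma \ref{comb}(a), now for $\mf a$, shows that $\mu\leq(\beta^+)^\natural$. These two orbits have the same dimension by Lemma \ref{comb}(b), so they are equal. Thus $\pi$ reaches $(\beta^+)^\natural\cup\beta^-=d(\alpha)$.

The last assertion follows by taking $\lambda$ regular and using Proposition \ref{triang}(b).
\end{proof}

\begin{rem}
The $L$-packets of $\SSp(4,F)$ are obtained from those of $\GSp(4,F)$ by restriction \cite{GT2,CG}. This changes neither the adjoint $L$-function nor the orbits reached. So Theorem \ref{main} contains the criterion of \cite{AS}. Table \ref{polar} lists the polar orbits for $\GSp(4)$, read off from the root vectors in \cite[\S3]{AS}.
\end{rem}

Liu, Lo and Shahidi conjectured that each maximal element of the set $\{d(\alpha(\varphi_{\hat\pi})):\pi\in\Pi_\varphi\}$ is reached by a member of $\Pi_\varphi$, and that $d(\alpha(\varphi))$ is reached by $\hat\pi$ for some $\pi\in\Pi_\varphi$; see \cite[Conj.\ 1.11(ii), 1.12(ii)]{HLLS}.

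\begin{theorem}\label{counter}
{\rm(a)} If $\alpha(\varphi)$ is special, then $\hat\pi$ reaches $d(\alpha(\varphi))$ for some $\pi\in\Pi_\varphi$.

{\rm(b)} The group $\SO(11,F)$ has an $L$-packet $\{\pi\}$ such that $\pi$ does not reach $d(\alpha(\varphi_{\hat\pi}))$. In particular, the first assertion of Theorem \ref{main} fails for $L$-packets.

{\rm(c)} For $n=1+[F^\times:F^{\times2}]$, the group $\SO(2n+1,F)$ has an $L$-packet $\Pi_\varphi=\{\pi\}$ such that $\hat\pi$ does not reach $d(\alpha(\varphi))$.
\end{theorem}

\begin{proof}
\underline{Case (a):} Write $\varphi=\varphi_1^*$. Theorem \ref{main} for $\varphi_1$ and Proposition \ref{triang}(c) give $\pi$ with $\varphi_\pi\geq\varphi$ such that $\hat\pi$ reaches $d(\alpha(\varphi))$. By Proposition \ref{upper}, $d(\alpha(\varphi_\pi))=d(\alpha(\varphi))$. A special orbit is the largest in its fibre under $d$. So $\varphi_\pi=\varphi$ by (\ref{strict}).

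\smallskip
\underline{Case (b):} Let $\tau$ be a supercuspidal representation of $\GL(2,F)$ with trivial central character, and $\sigma$ the same representation of $\SO(3,F)$. Put
$$
 \delta=(\nu^{1/2}\tau)[2],\qquad\varphi=\delta\oplus\delta^\vee\oplus\tau,\qquad\varphi_1=\tau[3]\oplus\tau\oplus\tau.
$$
Then $\Pi_\varphi=\{\pi\}$, with $\pi$ the Langlands quotient of $\delta\rtimes\sigma$. The tempered parameter $\varphi_1$ corresponds to the open orbit. The words of $\delta\rtimes\sigma$ are
$$
 (\nu\tau,\tau)\ \text{twice},\qquad(\tau,\nu\tau),\qquad(\tau,\nu^{-1}\tau).
$$
The last belongs to $\pi$. The first two belong to a single constituent, since $\Jac_{\nu\tau}(\delta\rtimes\sigma)=\tau\rtimes\sigma$ is irreducible: the $L$-packet of $\tau^{\oplus3}$ is a singleton.

The generic constituent $\pi_1$ of $\delta\rtimes\sigma$ has parameter $\varphi_1$ by Theorem \ref{main}. It is thus a summand of $\tau\rtimes\sigma_3$, where $\Pi_{\tau[3]}=\{\sigma_3\}$, and contains the word $(\tau,\nu\tau)$. It also embeds in some $\gamma\rtimes\sigma$ with $\gamma$ irreducible, necessarily generic. So it contains a word with non-increasing exponents, which must be $(\nu\tau,\tau)$.

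The only word of $\pi$ is therefore $(\tau,\nu^{-1}\tau)$, and the only word of $\hat\pi$ is $(\tau,\nu\tau)$. By Casselman's criterion $\hat\pi$ is tempered. Hence $\varphi_{\hat\pi}=\varphi_1$, and $d(\alpha(\varphi_1))=d(3,3,1^4)=(7,2,2)$.

Suppose that $\pi$ reaches $(7,2,2)$. By Proposition \ref{upper}, this is then the type of a maximal orbit. Such an orbit contains a regular nilpotent element of $\mf{gl}(2)\oplus\mf{so}(7)$. By (W1) and (W2), $\Jac_\tau\pi$ has a generic constituent. Its only word is $(\nu^{-1}\tau)$, so its parameter is $\nu\tau\oplus\tau\oplus\nu^{-1}\tau$. The adjoint $L$-function of this parameter has a pole at $s=1$, a contradiction.

\smallskip
\underline{Case (c):} Let $\xi$ run through all $n-1$ characters of $F^\times/F^{\times2}$, and put
$$
 \varphi=1[2]\oplus\bigoplus_\xi(\nu^{1/2}\xi\oplus\nu^{-1/2}\xi).
$$
Then $\alpha(\varphi)=(2,1^{2n-2})$ and $d(\alpha(\varphi))=(2n-1,1,1)$. The packet consists of the unique irreducible subrepresentation $\pi$ of $\prod_\xi\nu^{-1/2}\xi\rtimes\St_{\SO(3)}$, in which the characters may be taken in any order. Let $\pi_\xi$ be the irreducible subrepresentation of $\nu^{-1/2}\xi\rtimes\St_{\SO(3)}$. For \emph{every} $\xi$, it follows that $\hat\pi$ is a constituent of
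\begin{equation}\label{every}
 \prod_{\xi'\neq\xi}\nu^{-1/2}\xi'\rtimes\hat\pi_\xi.
\end{equation}

As a representation of $\PGSp(4,F)$, in the notation of \cite{AS}, $\hat\pi_\xi$ is of type VIb if $\xi=1$ and of type Vb or Vc otherwise. It is not generic. By Roberts and Schmidt \cite[Thm.\ 6.2.2]{RS}, it has no Bessel functional for the quadratic algebra attached to $\xi$.

For $X\in\mf{so}(2l+1)$ put $Q_X(v)=(-1)^l(X^{2l-2}v,v)$. If $X_0\in\mf{so}(5)$ is subregular nilpotent, the non-zero values of $Q_{X_0}$ form one square class. On smaller orbits $Q_{X_0}=0$. The rational subregular orbits correspond bijectively both to these square classes and, through their centralizers, to the quadratic algebras. Let $a_\xi$ be the class corresponding to $\xi$. By (W1), $Q_{X_0}$ does not represent $a_\xi$ for any $X_0$ in the closure of an orbit occurring in $\hat\pi_\xi$.

Let $X$ lie in an orbit occurring in $\hat\pi$. By (W3) applied to (\ref{every}), we may conjugate $X$ into $X_0+\mf n$ for such an $X_0$. Then $X^{n-2}v$ is orthogonal to the isotropic flag defining $\mf n$. Its image $u$ in the five-dimensional subquotient satisfies $Q_X(v)=Q_{X_0}(u)$. So $Q_X$ does not represent $a_\xi$. This holds for all $\xi$, whence $Q_X=0$ and $X^{2n-2}=0$. Therefore $\hat\pi$ does not reach $(2n-1,1,1)$.
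\end{proof}

\begin{table}[ht]
\centering
\caption{Polar orbits for $\GSp(4)$}\label{polar}
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|c|c|c|}\hline
 \text{type in \cite{AS}}&\dim\PP_\varphi&\alpha^*(\varphi)\text{ in }\mf{sp}(4)&d(\alpha^*(\varphi))\text{ in }\mf{so}(5)\\\hline\hline
 \text{generic packets}&0&(1^4)&(5)\\\hline
 \text{IIb, IVb, Vb, Vc, VIc}&1&(2,1,1)&(3,1,1)\\\hline
 \text{IIIb; IVc; Vd; VId}&1\text{ or }2;\ 1;\ 2;\ 3&(2,2)&(3,1,1)\\\hline
 \text{IVd}&2&(4)&(1^5)\\\hline
\end{array}
$$
\end{table}

\end{document}
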